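\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\vt}{\vartheta}
\newcommand{\vs}{\varsigma}
\newcommand{\wt}{\widetilde}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
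\newcommand{\app}{\mathrm{app}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}

\title{Well-posedness for SQG sharp fronts in $H^{7/4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that sharp fronts of the surface quasigeostrophic (SQG) equation are locally well-posed in $H^s$ for every $s\ge\frac74$, with Lipschitz dependence on the data in the $L^2$ distance between curves. The previous threshold was $s=2$. We also prove that this Lipschitz dependence fails for every $s<\frac74$, already near the circle.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the surface quasigeostrophic (SQG) equation
\begin{equation}\label{SQG}
\p_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{-\frac12}\theta,\qquad \text{in }\R^2.
\end{equation}
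It describes the surface temperature of a rapidly rotating stratified fluid, and it is a classical two-dimensional model for the 3D Euler equations \cite{CMT}. A \emph{sharp front}, or patch, is a weak solution
\begin{equation}\label{front}
\theta(\cdot,t)=\theta^0\,\mathbf 1_{D(t)},
\end{equation}
where $D(t)$ is the interior of a simple closed curve. After a rescaling of time and a reflection we may take $\theta^0=2\pi$.

Rodrigo \cite{R} solved the Cauchy problem for $C^\infty$ periodic fronts. Gancedo \cite{G} constructed patches with $H^k$ boundary, $k\ge3$, and C\'ordoba, C\'ordoba and Gancedo \cite{CCG} proved uniqueness in $C^{2,\delta}$. Gancedo, Nguyen and Patel \cite{GNP} obtained well-posedness in $H^s$ for all $s>2$, which allows unbounded curvature. They left the case $s=2$ open, and it was recently settled by Chen and Sun \cite{CS}. For the less singular generalized SQG equations, $H^2$ patches were studied in \cite{GP,JZ,CS}, and Kiselev and Luo \cite{KL} proved ill-posedness in H\"older spaces and in a range of $W^{2,p}$ spaces with $p\neq 2$. For SQG fronts that are graphs over the line, Ai and Avadanei \cite{AA1,AA2} lowered the threshold of \cite{HSZ} to $s>2$ by normal form methods.

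All of these results for SQG require square integrable curvature, whereas the exponent given by scaling is $\frac32$. We show that dispersion allows one to go a quarter of a derivative below $H^2$, where the curvature need not even be a measure. We also show that, for Lipschitz stability, one cannot go further.

Let $\T=\R/2\pi\mathbb Z$. For a closed curve $x:\T\to\R^2\simeq\mathbb C$ write
\[
x_-=x(\g)-x(\g-\eta),\qquad F(x)=\frac{|\eta|}{|x_-|},\quad |\eta|\le\pi .
\]
Let $\cX_M$ be the set of counterclockwise curves with $|\p_\g x|$ constant, $\|x\|_{H^{7/4}}\le M$ and $\|F(x)\|_{L^\infty}\le M$. An \emph{$H^{7/4}$ sharp front} on $[0,T]$ is a family $D(t)$ whose boundaries are parametrized by elements of a single set $\cX_M$, and which satisfies
\begin{equation}\label{weak}
\int_{D(t)}\varphi-\int_{D(0)}\varphi=\int_0^t\int_{D(t')}u\cdot\nabla\varphi\qquad\forall\varphi\in C_c^\infty(\R^2),\ t\in[0,T].
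\end{equation}
We compare two domains, as in \cite{JZ}, through the $L^2$ distance between their boundaries:
\[
d(D,\wt D)^2=\int_{\p D}\dist(\cdot,\p\wt D)^2+\int_{\p\wt D}\dist(\cdot,\p D)^2 .
\]

\begin{theo}\label{theo:front}
For every $M$ there exist $T,C>0$ with the following properties. If $\p D(0)$ is parametrized by an element of $\cX_M$, there is a unique $H^{7/4}$ sharp front on $[0,T]$ starting from $D(0)$. If $\p D(0)$ is of class $H^s$ with $s\ge\frac74$, so is $\p D(t)$. Any two such fronts satisfy
\begin{equation}\label{Lip}
d(D(t),\wt D(t))\le C\,d(D(0),\wt D(0)),\qquad t\in[0,T].
\end{equation}
\end{theo}

\begin{theo}\label{theo:sharp}
Let $s<\frac74$. There are times $t_n\to0$ and smooth sharp fronts $D_n$, $\wt D_n$ on $[0,t_n]$, bounded by curves $\alpha\mapsto e^{f_n(\alpha,t)+i\alpha}$ and $\alpha\mapsto e^{\wt f_n(\alpha,t)+i\alpha}$, such that
\[
\sup_{t\le t_n}\|(f_n,\wt f_n)(t)\|_{H^s\cap C^1}\to0\qquad\text{and}\qquad\frac{d(D_n(t_n),\wt D_n(t_n))}{d(D_n(0),\wt D_n(0))}\to\infty .
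\]
\end{theo}

\subsection{Contour dynamics equation and reparametrization}
Put $a\wedge b=a_1b_2-a_2b_1$ and $\Psi(z)=\int_D|z-z'|^{-1}dz'$, so that $u=\nabla^\perp\Psi$. The boundary moves with the normal component of $u$ exactly when
\begin{equation}\label{normal}
\p_tx\wedge\p_\g x=-\p_\g[\Psi(x)]=\int_\T\frac{\p_\g x(\g)\wedge\p_\g x(\g-\eta)}{|x_-|}\,d\eta .
\end{equation}
Following \cite{G}, we choose the tangential velocity so that $\ell(t)=|\p_\g x(\g,t)|$ does not depend on $\g$. This gives
\begin{gather}
\p_tx=Q+\lambda\,\p_\g x,\qquad Q=\int_\T\frac{\p_\g x_-}{|x_-|}\,d\eta,\label{CDE}\\
\lambda(\g)=\int_{-\pi}^\g\big(\Gamma-\langle\Gamma\rangle\big),\qquad\Gamma=\frac1{2\ell^2}\int_\T\frac{(x_-\cdot\p_\g x)\,|\p_\g x_-|^2}{|x_-|^3}\,d\eta,\label{ld}
\end{gather}
where $\langle\cdot\rangle$ is the mean over $\T$. This is the system of \cite{G,GNP}, with $\lambda$ written as in \cite{CS}. In this form $Q$ and $\lambda$ are continuous maps from $\cX_M\subset H^{7/4}$ to $C(\T)$. The parametrized version of Theorem \ref{theo:front} reads as follows.

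\begin{theo}\label{theo:main}
Let $s\ge\frac74$ and $x^o\in H^s\cap\cX_M$. There is $T>0$, depending only on $M$, such that \eqref{CDE}--\eqref{ld} has a unique constant speed solution
\[
x\in C([0,T];H^s(\T))\cap C^1([0,T];C(\T))
\]
with $F(x)$ bounded and $x|_{t=0}=x^o$. The map $x^o\mapsto x$ is continuous from $H^s\cap\cX_M$ to $C([0,T];H^s)$.
\end{theo}

\subsection{On the proof}
Write $\p_\g x=\ell e^{i(\g+v)}$, so that $x\in H^{7/4}$ corresponds to $v\in H^{3/4}$. In Section \ref{sec:angle} we show that $v$ solves
\[
\p_tv=2\log|D|\,\p_\g v+V\p_\g v+\cdots,
\]
and that its Sobolev norms grow at a rate $B^2$, where $B\simeq1+\|v\|_{\dot B^{1/2}_{\infty,2}}$. Balanced estimates of this type were obtained for graphs in \cite{AA1,AA2}. In the arclength parametrization they require no normal form.

For the linear flow, the $L^4_tL^\infty$ Strichartz estimate costs a quarter of a derivative, so that $H^{3/4}$ controls $B$ in $L^4_t$ with nothing to spare. The difficulty is that $V$ is only Lipschitz, while a lossless Strichartz estimate normally needs two derivatives of the coefficients. The remedy is that waves of frequency $N$ travel faster than the low frequency waves from which $V$ is built. In Section \ref{sec:V} we use this to prove that, after a truncation, $\p_\g^2V$ is a derivative along the rays of frequency $N$, up to an error $O(B^4)$. This kind of structure was discovered for quasilinear wave equations \cite{KR,ST}, and related ideas are used for water waves and cubic dispersive equations in \cite{Ai,IT}. In Section \ref{sec:Str} we deduce the Strichartz estimate without any loss, not even a logarithmic one. We use a phase space transform in the spirit of \cite{KT,ST}, with a different scale for each dyadic time separation. The a priori estimates are closed in Section \ref{sec:prop}.

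The $H^1$ contraction estimates of \cite{GNP,CS} are not available below $H^2$, where even a shift of the parameter is not Lipschitz in $H^1$. In Section \ref{sec:stab} we estimate the normal displacement of smooth solutions instead. Uniqueness of rough solutions then follows in Section \ref{sec:proof} from an argument of Bressan \cite{Br}.

Theorem \ref{theo:sharp} is proved in Section \ref{sec:sharp} by placing solitons of the focusing cubic Schr\"odinger equation on a circle. A formal reduction of the front equation to that equation appears in \cite{HS}, and the use of such approximations to disprove stability estimates goes back to \cite{KPV,CCT}.

\begin{rema}
Theorems \ref{theo:front} and \ref{theo:sharp} determine exactly the range of $s$ in which \eqref{Lip} holds. They do not decide whether existence, uniqueness or merely continuous dependence survive for $\frac32<s<\frac74$. That question remains open.
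\end{rema}

\section{A priori estimates for the tangent angle}\label{sec:angle}

\subsection{Preliminaries}
We write $\p=\p_\g$, $D=-i\p$ and $\|\cdot\|_p=\|\cdot\|_{L^p}$. The letters $\kappa,\mu,\nu,N$ denote dyadic integers. Let $P_\mu=p(D/\mu)$, where $p$ is smooth, even, supported in $\{\frac12\le|\xi|\le2\}$, and $\sum_\mu p(\xi/\mu)=1$ for $|\xi|\ge1$. Put $f_\mu=P_\mu f$ and $f_{\le\mu}=\sum_{\kappa\le\mu}f_\kappa$, so that these functions have mean zero. For $m\in C_c^\infty(\R)$, an integration by parts in the kernel gives the standard bound
\begin{equation}\label{cmt}
\|[m(D/\mu),V\p]f\|_p\les\|\p V\|_\infty\|f\|_p,\qquad 1\le p\le\infty .
\end{equation}
We use without comment the standard tame estimates for products, compositions and inverses in $H^s(\T)$, and the continuity of composition and inversion of $H^s$ diffeomorphisms for $s>\frac32$; see \cite{BCD,IKT}. We also use the classical local theory.

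\begin{theo}[\cite{G,CCG,GNP}]\label{theo:classical}
Let $k\ge3$ be an integer, and let $x^o\in H^k$ have constant speed and $F(x^o)\in L^\infty$. Then \eqref{CDE}--\eqref{ld} has a unique constant speed solution in $C([0,T];H^k)$ with $F(x)$ bounded, where $T>0$ depends only on $\|x^o\|_{H^k}$ and $\|F(x^o)\|_\infty$.
\end{theo}

In this section $x$ is such a solution with $k\ge12$, $\p x=\ell e^{i(\g+v)}$ with $v$ periodic, and
\begin{equation}\label{hyp1}
\ell+\|F(x)\|_\infty+\sum_\mu\|v_\mu\|_\infty\le M_1 .
\end{equation}
Implicit constants may depend on $M_1$. Note that $\ell^{-1}\le\|F(x)\|_\infty$. Define
\[
B^2=1+\sum_\mu\mu\|v_\mu\|_\infty^2,\qquad\varpi(\eta)=|\eta|+\sum_\mu\min(1,\mu|\eta|)\|v_\mu\|_\infty,\qquad\varpi_\mu=\varpi(1/\mu).
\]
Then $\|v_\mu\|_\infty\le\varpi_\mu$ and $\|\p v_{\le\mu}\|_\infty\les\mu\varpi_\mu$. Young's inequality for sequences gives
\begin{equation}\label{sum}
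\int_{|\eta|\le2\pi}\frac{\varpi(\eta)^2}{\eta^2}\,d\eta+\sum_\mu\mu\varpi_\mu^2+\sum_{\kappa\le\mu}\kappa\log\Big(\frac{2\mu}\kappa\Big)\varpi_\kappa\varpi_\mu\les B^2 .
\end{equation}

\subsection{The equation for the angle}
Fix an even smooth $\zeta$, equal to $1$ for $|\eta|\le\frac\pi2$ and supported in $|\eta|\le\frac{3\pi}2$, with $\sum_n\zeta(\eta+2\pi n)=1$. For a periodic $f$ and $\g,\eta\in\R$, define elements of $C[0,1]$ by
\[
\Delta f(h)=f(\g-h\eta)-f(\g),\qquad\vt[f](h)=\Delta f(h)-h\eta .
\]
For $\vt\in C[0,1]$ put $A=\int_0^1e^{i\vt(h)}dh$ and
\[
\cW(\vt)=1-\frac{\re A}{|A|^3}\cos\vt(1),\qquad\cY(\vt)=\frac{\re A}{|A|^3}\sin\vt(1)-\vt(1).
\]
When $\vt=\vt[v]$ we have $x_-=\eta A\,\p x(\g)$, so $|A|\gtrsim1$ on the support of $\zeta$. We may therefore replace $|A|^{-3}$ by a smooth radial function that agrees with it for these values of $A$, and we do so. Set
\[
W[f]=\int_\R\cW(\vt[f])\frac{\zeta(\eta)\,d\eta}{\eta|\eta|},\qquad Y[f]=\int_\R\cY(\vt[f])\frac{\zeta(\eta)\,d\eta}{\eta|\eta|},\qquad\Omega(\xi)=2\xi\log|\xi|-2\xi .
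\]

\begin{lemm}\label{lemm:eq}
Replace $dt$ by $dt/\ell$ and translate $\g$ by a suitable function of time. Then, up to a function of time alone,
\begin{equation}\label{eq:v}
\p_tv=i\Omega(D)v+V\p v+V+Y[v]+\Sigma(D)v,
\end{equation}
where $\Sigma$ is a fixed symbol of order $0$, $\langle V\rangle=0$ and $\p V=W[v]-\langle W[v]\rangle$.
\end{lemm}

\begin{proof}
Let $\mathsf t=\p x/\ell$ and $g(\g,\g')=\ell/|x(\g)-x(\g')|$, with $\g'=\g-\eta$. Then
\[
g=\frac1{|\eta||A|},\qquad\p_\g g=-\frac{\re A}{\eta|\eta||A|^3},\qquad Q=\int_\T g\,\big(\mathsf t(\g)-\mathsf t(\g')\big)\,d\g'.
\]
The last integrand jumps at $\g'=\g$, which contributes $2\p\mathsf t$ to $\p Q$. Differentiating \eqref{CDE} and dividing by $\mathsf t$, we get
\[
\dot\ell+i\ell\p_tv=\int_\R\Big(-\frac{\re A\,(1-e^{i\vt(1)})}{\eta|\eta||A|^3}+\frac{i(1+\p v)}{|\eta||A|}\Big)\zeta\,d\eta+\ell\p\lambda+i(2+\ell\lambda)(1+\p v).
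\]
Put $V_0=2+\ell\lambda+b$ with $b=\int(|A|^{-1}-1)|\eta|^{-1}\zeta\,d\eta$. The imaginary part reads
\[
\ell\p_tv=\int_\R\frac{v(\g-\eta)-v(\g)+\eta\,\p v(\g)}{\eta|\eta|}\,\zeta\,d\eta+Y[v]+V_0(1+\p v).
\]
The integral is $i\Omega_\zeta(D)v$, where $\Omega_\zeta$ is odd and $\Omega_\zeta''(\xi)=2\int_0^\infty\zeta\sin(\xi\eta)d\eta=2/\xi+O(|\xi|^{-\infty})$. Hence $\Omega_\zeta-\Omega$ is a multiple of $\xi$ plus a symbol of order $0$.

Next differentiate $b=\int(g-|\eta|^{-1})\zeta(\g-\g')d\g'$. The term containing $\zeta'$ vanishes, because $g$ is periodic, $\sum_n\zeta'(\eta+2\pi n)=0$ and $\zeta'$ is odd. Thus
\[
\p b=\int_\R\Big(1-\frac{\re A}{|A|^3}\Big)\frac{\zeta\,d\eta}{\eta|\eta|}.
\]
Adding the value of $\ell\p\lambda$ given by the real part, we find $\p V_0=\dot\ell+W[v]$. We put $V=V_0-\langle V_0\rangle$ and remove the constant transport terms by a translation.
\end{proof}

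The two time variables are comparable, and the norms used below are translation invariant. We work with \eqref{eq:v} without further mention.

\subsection{Control of the nonlinear terms}
On $C[0,1]$ we use the supremum norm $\|\cdot\|$ and the norm $\|\varphi\|_*=|\varphi(1)|+\int_0^1|\varphi|$. The functional $\cW$ is even and $\cY$ is odd. Expanding $A$ shows that $\cY$ vanishes to third order at $0$ and that the quadratic part of $\cW$ is
\begin{equation}\label{W2}
\cW_2(\vt)=\frac12\vt(1)^2-\int_0^1\vt^2+\frac32\Big(\int_0^1\vt\Big)^2 .
\end{equation}
All of these functionals are smooth functions of $\vt(1)$ and of integrals of smooth functions of $\vt(h)$. By Taylor's formula, on bounded sets and for $n\ge1$,
\begin{equation}\label{dG}
|d^n\mathcal G(\vt)[\varphi_1,\dots,\varphi_n]|\les\|\vt\|^{(j-n)_+}\|\varphi_1\|\cdots\|\varphi_{n-1}\|\,\|\varphi_n\|_*
\end{equation}
for $(\mathcal G,j)=(\cW,2)$, $(\cY,3)$ and $(\cW-\cW_2,4)$. Define
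\[
e_\mu=\p_tv_\mu-i\Omega(D)v_\mu-V\p v_\mu .
\]

\begin{lemm}\label{lemm:e}
We have $\|\p V\|_\infty+\|\p\lambda\|_\infty\les B^2$. Moreover, for every integer $J\ge1$,
\begin{equation}\label{est:e}
\|e_\mu\|_\infty\les B^2\varpi_\mu,\qquad\|e_\mu\|_2\les_JB^2\sum_\nu\min\Big\{\Big(\frac\nu\mu\Big)^{\frac12},\Big(\frac\nu\mu\Big)^J\Big\}\|v_\nu\|_2 .
\end{equation}
\end{lemm}

\begin{proof}
The first claim follows from $\|\vt[v]\|\les\varpi$ and \eqref{sum}. For $\vs\in[0,1]$ put $v^{\nu,\vs}=v_{\le\nu/2}+\vs v_\nu$, with $v_{\le1/2}=0$. Since $Y[0]$ and $W[0]$ are constants, a telescoping sum gives, modulo constants,
\[
Y[v]=\sum_\nu Y^\nu,\qquad Y^\nu=\int_0^1dY[v^{\nu,\vs}]v_\nu\,d\vs,
\]
and likewise for $W$. For $j\ge0$ and $p\in\{2,\infty\}$, Bernstein's inequality yields
\[
\|\p^j\vt[v^{\nu,\vs}]\|\les\nu^j\varpi(\eta),\qquad\big\|\,\|\p^j\Delta v_\nu\|_*\big\|_{L^p_\g}\les\nu^j\min(1,\nu|\eta|)\|v_\nu\|_p .
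\]
By \eqref{dG}, \eqref{sum} and the Cauchy--Schwarz inequality in $\eta$,
\[
\|\p^jY^\nu\|_p\les\nu^jB^2\|v_\nu\|_p,\qquad\|\p^jW^\nu\|_p\les\nu^{j+\frac12}B\|v_\nu\|_p .
\]
Therefore
\begin{gather*}
\|P_\mu Y\|_p\les B^2\sum_\nu\min\{1,(\nu/\mu)^J\}\|v_\nu\|_p,\\
\|V_\mu\|_2\les\frac B\mu\sum_\nu\min\{1,(\nu/\mu)^J\}\nu^{\frac12}\|v_\nu\|_2,\qquad\|V_\mu\|_\infty\les\frac{B^2}\mu .
\end{gather*}
Now $e_\mu=[P_\mu,V\p]v+P_\mu(V+Y+\Sigma(D)v)$, and only the commutator remains. By \eqref{cmt}, the frequencies $\nu>\mu/16$ of $v$ contribute $O(B^2\sum_{\nu>\mu/16}\|v_\nu\|_p)$. The other frequencies contribute $P_\mu(V\p v_{\le\mu/16})$, which involves only the $V_\kappa$ with $\kappa\simeq\mu$. We conclude using $\|\p v_{\le\mu/16}\|_\infty\les\mu\varpi_\mu\les\mu^{1/2}B$.
\end{proof}

Call $\rho=(\rho_\mu)$ a \emph{weight} if $2^{3/4}\le\rho_{2\mu}/\rho_\mu\le C_\rho$ for all $\mu$, and put $\|v\|_\rho^2=\sum\rho_\mu^2\|v_\mu\|_2^2$.

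\begin{prop}\label{prop:energy}
For every weight with $\sup_t\|v\|_\rho<\infty$, and with constants depending on $M_1$ and $C_\rho$,
\[
\sum_\mu\rho_\mu^2\|e_\mu\|_2^2\les B^4\|v\|_\rho^2,\qquad\|v(t)\|_\rho\le\|v(0)\|_\rho\exp\Big(C\int_0^tB^2\Big).
\]
\end{prop}

\begin{proof}
The first bound follows from \eqref{est:e}, with $2^J>C_\rho$, and Schur's test. The second follows from it by Gr\"onwall's inequality, since $\frac d{dt}\|v_\mu\|_2\le\frac12\|\p V\|_\infty\|v_\mu\|_2+\|e_\mu\|_2$.
\end{proof}

\section{A priori estimates for the transport velocity}\label{sec:V}
In this section we assume, in addition to \eqref{hyp1}, that
\begin{equation}\label{hyp2}
\|v\|_{\dot H^{3/4}}\le M_1 .
\end{equation}
Then $\varpi(\eta)\les|\eta|^{1/4}$ for $|\eta|\le2\pi$. Since $|\cW(\vt)|\les\vt(1)^2+\int_0^1\vt^2$, we also have $\|V\|_\infty\les\|W[v]\|_1\les1$.

Fix $N\ge64$ and put $N'=N/64$. We translate $\g$ by $2t\log N$, which replaces $\Omega$ by
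\[
\Omega_N(\xi)=2\xi\log(|\xi|/N)-2\xi .
\]
The variable $c$ below stands for $\Omega_N'(\xi)=2\log(\xi/N)$. Let $V^\flat$ be the mean zero function with $\p V^\flat=W[v_{\le N'}]-\langle W[v_{\le N'}]\rangle$.

\begin{prop}\label{prop:G}
We have $|\p V^\flat|\les B^2$ and $|V-V^\flat|\les B^2/N$. There is a real function $G(t,\g,c)$, defined for $|c|\le4$, smooth in $(\g,c)$ and $C^1$ in $t$, such that for all $j\ge0$
\begin{gather}
|\p_c^jG|\les\min(B^2,N^{\frac12}),\label{G1}\\
\big|\p_c^j\big(\p_tG-(c+V^\flat)\p G-2\p^2V^\flat\big)\big|\les B^4 .\label{G2}
\end{gather}
The constants do not depend on $N$.
\end{prop}

The bound on $\p V^\flat$ is proved as in Lemma \ref{lemm:e}. For the rest we split $W=W_2+R$, where
\[
W_2[f]=\int_\R\cW_2(\Delta f)\frac{d\eta}{\eta|\eta|},\qquad R[f]=\int_\R\cR(\eta,\Delta f)\frac{d\eta}{\eta|\eta|},\qquad\cR(\eta,\varphi)=\zeta(\eta)\cW(\varphi-h\eta)-\cW_2(\varphi).
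\]
Accordingly, $G$ will be a sum $G_2+G_R$. We write $\cD=\p_t-(c+V)\p$, and we fix an even $\wt p\in C_c^\infty(\{\frac14<|\xi|<4\})$ equal to $1$ on the support of $p$.

\subsection{Control of $W_2$}
Let $\mathsf l(a)=a\log|a|$. We have
\[
\int_\R\frac{(e^{-ia\eta}-1)(e^{-ib\eta}-1)}{\eta|\eta|}\,d\eta=2i\big(\mathsf l(a+b)-\mathsf l(a)-\mathsf l(b)\big).
\]
This is homogeneous of degree one in $(a,b)$, so the first two terms of \eqref{W2} cancel in $W_2$. For the third term take $a=h\xi_1$, $b=h'\xi_2$ and integrate over $h,h'\in[0,1]$. We find that $W_2$ is the quadratic form with the symmetric symbol $i(\xi_1+\xi_2)\,\mathsf v(\xi_1,\xi_2)$, where
\[
\mathsf v=\frac{(1+z)^2\log|1+z|}{2z}-\frac12-\frac{z(z+3)\log|z|}{2(1+z)},\qquad z=\frac{\xi_1}{\xi_2}.
\]
Near $z=0$ we have $|(z\p_z)^j\mathsf v|\les|z|\,|\log|z||$. The only other singularity is $(1+z)^2\log|1+z|$, which belongs to $H^{9/4}_{loc}$. Hence, for $\kappa\le\mu$,
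\[
\|\mathsf v(\kappa\xi_1,\mu\xi_2)\wt p(\xi_1)\wt p(\xi_2)\|_{H^{9/4}(\R^2)}\les\frac\kappa\mu\log\frac{2\mu}\kappa .
\]
Since $\frac94>2$, a symbol $m$ with $\|m(\kappa\,\cdot,\mu\,\cdot)\|_{H^{9/4}}\le1$ acts as
\begin{equation}\label{kernel}
m(f,g)(\g)=\iint K(a,b)f(\g-a)g(\g-b)\,da\,db,\qquad\iint|K|\,(1+\kappa|a|+\mu|b|)\,da\,db\les1 .
\end{equation}
It follows from \eqref{sum} that
\begin{equation}\label{tail2}
W_2[v]-W_2[v_{\le N'}]=\p f_0,\qquad\|f_0\|_\infty\les\sum_{\mu>N'}\sum_{\kappa\le\mu}\frac\kappa\mu\log\Big(\frac{2\mu}\kappa\Big)\varpi_\kappa\varpi_\mu\les\frac{B^2}N .
\end{equation}

Next consider
\[
\mathsf s(\xi_1,\xi_2)=\frac{\Omega_N(\xi_1)+\Omega_N(\xi_2)}{\xi_1+\xi_2}=\int_0^1\Omega_N'\big(h\xi_1-(1-h)\xi_2\big)dh=2\log\frac{|\xi_2|}N-2+\frac{2z\log|z|}{1+z}.
\]
If $|\xi_1|,|\xi_2|\le4N'$, the second expression shows that $\mathsf s\le-5$. So for $|c|\le4$ and $\kappa\le\mu\le N'$, the function $(\mathsf s(\kappa\xi_1,\mu\xi_2)-c)^{-1}$ has bounded derivatives of all orders on the support of $\wt p\otimes\wt p$. Define
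\[
G_2=\sum_{\kappa,\mu\le N'}m_c(v_\kappa,v_\mu),\qquad m_c=\frac{2i(\xi_1+\xi_2)\mathsf v}{\mathsf s-c}.
\]
For $\kappa\le\mu$, the corresponding term has the form \eqref{kernel} with a kernel of size $\kappa\log(2\mu/\kappa)$. Thus $|G_2|\les B^2$ and $|\p G_2|\les NB^2$.

Apply $\cD$ to this term and insert $\p_tv_\kappa=i\Omega_N(D)v_\kappa+V\p v_\kappa+e_\kappa$, and the same for $v_\mu$. The dispersive terms and $-c\p$ together multiply the symbol by $i(\xi_1+\xi_2)(\mathsf s-c)$. After summation they give exactly $2\p W_2[v_{\le N'}]$. In the remaining terms, $v_\kappa(\g-a)$ is replaced by
\[
e_\kappa(\g-a)+\big(V(\g-a)-V(\g)\big)\p v_\kappa(\g-a)=O\big(B^2(1+\kappa|a|)\varpi_\kappa\big),
\]
or the same replacement is made in $v_\mu$. By \eqref{kernel} and \eqref{sum},
\begin{equation}\label{DG2}
|\cD G_2-2\p W_2[v_{\le N'}]|\les B^4 .
\end{equation}

\subsection{Control of $R$}
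Write $\wt v=v^{\mu,\vs}$, so that $R[v_{\le\mu}]-R[v_{\le\mu/2}]=\int_0^1dR[\wt v]v_\mu\,d\vs$. For $|\eta|\le\frac\pi2$ we have
\[
\cR=(\cW-\cW_2)(\varphi-h\eta)+\cW_2(\varphi-h\eta)-\cW_2(\varphi),
\]
and $\cR=-\cW_2$ for $|\eta|\ge\frac{3\pi}2$. So at $\varphi=\Delta\wt v$, and with the last argument measured in $\|\cdot\|_*$, \eqref{dG} gives
\begin{equation}\label{dR}
\|d\cR\|+\|\eta\p_\eta d\cR\|\les\min(1,|\eta|+\varpi^2),\qquad\|d^2\cR\|\les\min(1,\varpi^2).
\end{equation}
Here $\p_\eta$ acts only on the first variable of $\cR$. Consequently
\begin{equation}\label{dR2}
\|dR[\wt v]f\|_\infty\les B^2\log(2\mu)\big(\|f\|_\infty+\mu^{-3}\|\p f\|_\infty\big),\qquad\|d^2R[\wt v](f,g)\|_p\les B^2\|f\|_\infty\|g\|_p .
\end{equation}
Translation invariance gives
\begin{equation}\label{Leib}
\p\big(dR[\wt v]g\big)=dR[\wt v]\p g+d^2R[\wt v](\p\wt v,g).
\end{equation}

Take $g=\p^{-1}v_\mu$ in \eqref{Leib} and sum over $\mu>N'$. By \eqref{hyp2} we have $\|g\|_\infty\les\mu^{-5/4}$, $\|g\|_2\les\mu^{-7/4}$ and $\|\p\wt v\|_\infty\les\mu^{3/4}$. Therefore
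\begin{equation}\label{tailR}
R[v]-R[v_{\le N'}]=\p f_1+f_2,\qquad\|f_1\|_\infty+\|f_2\|_2\les B^2/N .
\end{equation}

For $\mu\le N'$ put
\[
g_\mu=n_\mu(D)v_\mu,\qquad n_\mu(\xi)=\frac{\wt p(\xi/\mu)}{\Omega_N(\xi)/\xi-c},\qquad G_R=2\sum_{\mu\le N'}\int_0^1dR[\wt v]g_\mu\,d\vs .
\]
The denominator has size $\log(N/\mu)$, so $\|g_\mu\|_\infty\les\varpi_\mu/\log(N/\mu)$. Since $\varpi_\mu\les\mu^{-1/4}$, \eqref{dR2} and \eqref{Leib} give $|G_R|\les B^2$ and $|\p G_R|\les NB^2$. Moreover
\[
(\p_t-c\p)g_\mu=\p v_\mu+V\p g_\mu+\wt e_\mu,\qquad\wt e_\mu=[n_\mu(D),V\p]v_\mu+n_\mu(D)e_\mu,
\]
with $\|\wt e_\mu\|_\infty\les B^2\varpi_\mu$ and $\|\p\wt e_\mu\|_\infty\les B^2\mu^2$. Using \eqref{Leib} we obtain
\[
\cD\big(dR[\wt v]g_\mu\big)-\p\big(dR[\wt v]v_\mu\big)=I_1+I_2+I_3,
\]
where
\begin{align*}
I_1&=d^2R[\wt v]\big((\p_t-c\p)\wt v,g_\mu\big)-V\,d^2R[\wt v](\p\wt v,g_\mu)-d^2R[\wt v](\p\wt v,v_\mu),\\
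I_2&=dR[\wt v]\wt e_\mu,\\
I_3&=dR[\wt v](V\p g_\mu)-V\,dR[\wt v]\p g_\mu .
\end{align*}
The equation for $v_\kappa$ gives $\|(\p_t-c\p)\wt v\|_\infty\les B^2+\sum_{\kappa\le\mu}\kappa\log(N/\kappa)\varpi_\kappa$. Also $\log(N/\kappa)\les\log(N/\mu)\log(2\mu/\kappa)$. Hence
\[
|I_1|\les B^4\varpi_\mu+B^2\sum_{\kappa\le\mu}\kappa\log\Big(\frac{2\mu}\kappa\Big)\varpi_\kappa\varpi_\mu,\qquad|I_2|\les B^4\mu^{-\frac14}\log(2\mu).
\]

For $I_3$ define $\psi\in C[0,1]$ by $\psi(h)=\frac{V(\g)-V(\g-h\eta)}{h\eta}$. Then
\[
\Delta(V\p g_\mu)-V(\g)\,\Delta(\p g_\mu)=\psi\,\eta\,\p_\eta\Delta g_\mu,\qquad\|\psi\|+\|\eta\p_\eta\psi\|\les B^2 .
\]
Since $V$ is bounded, we also have $\|\psi\|_*\les B^2(1+|\eta|)^{-1/2}$. We integrate by parts in
\[
I_3=\int_\R d\cR(\eta,\Delta\wt v)\big[\psi\,\p_\eta\Delta g_\mu\big]\frac{d\eta}{|\eta|}.
\]
There are no boundary terms. Using \eqref{dR} and $\|\p_\eta\Delta\wt v\|\les\mu\varpi_\mu$, we get
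\begin{align*}
|I_3|&\les B^2\varpi_\mu\int_\R\frac{\min(1,|\eta|+\varpi^2)\min(1,\mu|\eta|)}{\eta^2}\,d\eta+B^2\mu\varpi_\mu^2\int_\R\frac{\min(1,\varpi^2)}{|\eta|(1+|\eta|)^{1/2}}\,d\eta\\
&\les B^4\mu^{-\frac14}\log(2\mu)+B^2\mu\varpi_\mu^2 .
\end{align*}
Summing over $\mu\le N'$ with \eqref{sum} gives
\begin{equation}\label{DGR}
|\cD G_R-2\p R[v_{\le N'}]|\les B^4 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:G}]
The bound on $V-V^\flat$ follows from \eqref{tail2} and \eqref{tailR}. Let $G=G_2+G_R$. Then $|(V-V^\flat)\p G|\les B^4$, so \eqref{DG2} and \eqref{DGR} give \eqref{G2} for $j=0$. Only the frequencies $\mu\le N'$ enter $G$. Hence the bound $|G|\les B^2$ also holds with $B^2$ replaced by $1+\sum_{\mu\le N'}\mu\|v_\mu\|_\infty^2\les N^{1/2}$. Finally, a derivative in $c$ either raises the power of the denominator in $m_c$ or $n_\mu$, or falls on the factor $c$ in $I_1$. All the estimates above are unchanged by this.
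\end{proof}

\section{Strichartz estimates}\label{sec:Str}
This section concerns a linear equation on the real line. Fix a real $\omega_1\in C_c^\infty(0,\infty)$ such that $\omega(\xi)=N\omega_1(\xi/N)$ equals $\Omega_N(\xi)$ on $[N/8,8N]$. Let $V(t,\g)$ and $G(t,\g,c)$ be real, periodic in $\g$, and as regular as $V^\flat$ and $G$ in Proposition \ref{prop:G}. Put
\[
\cH=i\omega(D)+V\p+\tfrac12\p V,\qquad E=\p_tG-(c+V)\p G-2\p^2V .
\]
The operator $\cH$ is skew-adjoint, so its propagator $S(t,t')$ is unitary on $L^2(\R)$.

\begin{prop}\label{prop:Str}
For every $C_0$ there are $T_0$, $N_0$ and $C$ with the following property. Let $N\ge N_0$ and $T\le T_0$. Suppose that for $t\in[0,T]$, $|c|\le4$ and $0\le j\le5$,
\[
|\p V|+|\p_c^jG|\le\beta(t),\qquad|\p_c^jG|\le C_0N^{\frac12},\qquad|\p_c^jE|\le\beta(t)^2,\qquad T^{\frac14}\|\beta\|_{L^2(0,T)}\le1 .
\]
Then every $w\in C([0,T];L^2(\R))$ with spectrum in $[N/3,3N]$ satisfies
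\[
\|w\|_{L^4L^\infty}\le CN^{\frac14}\big(\|w(0)\|_2+\|(\p_t-\cH)w\|_{L^1L^2}\big).
\]
\end{prop}

In this section implicit constants depend only on $C_0$. On an interval of length $O(\tau)$ with $\tau\le T$ we have
\begin{equation}\label{beta}
\int\beta\les\tau^{\frac14},\qquad\tau\int\beta^2\les\tau^{\frac12}.
\end{equation}
We shall use the function
\[
\cE=E+2\p V\,\p_cG-(G+\p V)G,\qquad|\p_c^j\cE|\les\beta^2\quad(j\le4).
\]

\subsection{The rays}
With $c=2\log(\xi/N)$, the rays in $\R\times(0,\infty)$ are the solutions of
\[
\dot y=-c-V(t,y),\qquad\dot\xi=\xi\,\p V(t,y).
\]
The second equation means $\dot c=2\p V(t,y)$. The flow preserves $dy\,d\xi$.

\begin{lemm}\label{lemm:ray}
Let $T_0$ be small. On rays with $\xi(t')\in[N/5,5N]$ we have $|c|\le4$ on $[0,T]$ and
\[
\frac{\p y(t)}{\p\xi(t')}\simeq-\frac{t-t'}N .
\]
\end{lemm}

\begin{proof}
The first claim follows from \eqref{beta} and $2\log5<4$. Let $(y_1,c_1)$ be the derivative of $(y,c)$ with respect to $c(t')$. Then $\dot y_1=-c_1-\p V\,y_1$ and $\dot c_1=2\p^2V\,y_1$. Along the ray, $\frac d{dt}G=E+2\p^2V+2\p V\p_cG$. So $\wt c_1=c_1-Gy_1$ satisfies
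\[
\dot y_1=-\wt c_1-(G+\p V)y_1,\qquad\dot{\wt c}_1=G\wt c_1-\cE y_1,\qquad(y_1,\wt c_1)(t')=(0,1).
\]
By \eqref{beta}, $\wt c_1=1+O(T^{1/4})$ and $y_1=-(t-t')(1+O(T^{1/4}))$.
\end{proof}

\subsection{The wave packets}
Let $\chi_1\in C_c^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$. Given $t$, $y$ and $\xi\in[N/5,5N]$, define $q$, $k$ and $\phi$ as functions of $\g\in\R$ by
\[
\p q=\chi_1\Big(\frac{N^{1/2}(\g-y)}{2\delta}\Big)G(t,\g,q),\quad q|_{\g=y}=c,\qquad k=Ne^{q/2},\qquad\phi=\int_y^\g k .
\]
Here $\delta$ is a small constant. Gr\"onwall's inequality gives, for $j\le4$ and uniformly in small $\delta$,
\begin{equation}\label{est:q}
|\p\p_c^jq|\les\min(\beta,N^{\frac12}),\qquad|\p_c^j(q-c)|\les\min\big(\delta,\ \beta|\g-y|,\ N^{\frac12}|\g-y|\big).
\end{equation}
We fix $\delta=\delta(C_0)$ so that $|q|\le4$ and $\frac12\le\p_\xi k\le2$, and we take $T_0\le\delta^2$. In particular $k\in[N/8,8N]$. For any two points $\g,\g'$,
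\begin{equation}\label{phase}
|\p_\xi(\phi(\g)-\phi(\g'))|\simeq|\g-\g'|,\qquad|\p_\xi^j(\phi(\g)-\phi(\g'))|\les N^{1-j}|\g-\g'|\quad(j\le4).
\end{equation}

Fix $\tau\in[1/N,T]$ and $t_0\in[0,T]$, consider times with $|t-t_0|\le4\tau$, and put
\[
r=(\tau/N)^{\frac12},\qquad z=(\g-y)/r,\qquad\eps_\tau=\tau^{\frac14}+(N\tau)^{-\frac12}.
\]
Write $\langle z\rangle=(1+z^2)^{1/2}$. A function $b(\g,y,\xi)$ supported in $\xi\in[N/5,5N]$ is an \emph{amplitude of size $\eps$} if $|(N\p_\xi)^jb|\les\eps\langle z\rangle^{-2}$ for $j\le2$. No regularity in $\g$ or $y$ is required. Define
\[
\cT[b]w(y,\xi)=(2\pi r)^{-\frac12}\int_\R e^{-i\phi}\,\overline b\,w\,d\g .
\]
The kernel of $\cT[b]^*\cT[b]$ is
\begin{equation}\label{TT}
\frac1{2\pi r}\iint e^{i(\phi(\g)-\phi(\g'))}\,b(\g,y,\xi)\,\overline{b(\g',y,\xi)}\,d\xi\,dy .
\end{equation}
By \eqref{phase} and two integrations by parts in $\xi$, it is $O(\eps^2N\langle N(\g-\g')\rangle^{-2})$. Schur's test gives
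\begin{equation}\label{Bessel}
\|\cT[b]\|_{L^2(d\g)\to L^2(dy\,d\xi)}\les\eps .
\end{equation}

Let $a\in C_c^\infty(\frac15,5)$ be real and equal to $1$ on $[\frac14,4]$. Define
\[
\chi(\sigma,z)=\chi_1(\tau^{\frac12}z/\delta)\,e^{i\sigma\p_z^2}\big(\pi^{-\frac14}e^{-z^2/2}\big),\qquad b=a(\xi/N)\,\chi\Big(-\frac{t-t_0}{\xi r^2},z\Big),\qquad\cT_t=\cT[b].
\]
The relevant values of $\sigma$ satisfy $|\sigma|\le20$. For these, $\chi$ and $\tau^{-1}(\p_\sigma-i\p_z^2)\chi$ are bounded in the Schwartz class in $z$, together with their derivatives in $\sigma$. On the support of $b$ we have $|\g-y|\le\delta N^{-1/2}$, so $\p q=G(t,\g,q)$ there.

\begin{lemm}\label{lemm:iso}
We have $\|\cT_{t_0}^*\cT_{t_0}-a^2(D/N)\|_{L^2\to L^2}\les\eps_\tau$.
\end{lemm}

\begin{proof}
In \eqref{TT} replace $k$ by $(1-\vs)\xi+\vs k$, for which \eqref{phase} still holds. Differentiation in $\vs$ produces the factor $i\int_{\g'}^\g(k-\xi)$. By \eqref{est:q}, this factor and its first three derivatives $N\p_\xi$ are $O(\tau^{1/2}N|\g-\g'|(|z|+|z'|))$, where $z'=(\g'-y)/r$. After three integrations by parts, the kernels for $\vs=0$ and $\vs=1$ are seen to differ by $O(\tau^{1/2}N\langle N(\g-\g')\rangle^{-2})$. For $\vs=0$ the kernel is that of $a^2(D/N)$ multiplied by
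\[
r^{-1}\int\chi(0,z)\chi(0,z')\,dy=1+O\big(\tau+|\g-\g'|/r\big).
\]
Since $Nr=(N\tau)^{1/2}$, Schur's test completes the proof.
\end{proof}

\begin{lemm}\label{lemm:packet}
Let $(y,\xi)$ move along a ray. Then
\[
(\p_t-\cH)(e^{i\phi}b)=e^{i\phi}(2i\xi\,b+e),
\]
where $e=e(t,\g,y,\xi)$ is an amplitude of size $1+\beta+\tau\beta^2+\tau^{-1}(N\tau)^{-1/2}$.
\end{lemm}

\begin{proof}
In this proof $O(\eps)$ denotes an amplitude of size $\eps$, and $\p_t$ includes the motion of $(y,\xi)$. Let $\check\omega(\eta)=N^2\check\omega_1(N\eta)$ be the convolution kernel of $\omega(D)$. Then
\[
e^{-i\phi}\omega(D)(e^{i\phi}b)=\int\check\omega(\eta)\,e^{-ik(\g)\eta}\,e^{i\varrho}\,b(\g-\eta)\,d\eta,\qquad\varrho=\phi(\g-\eta)-\phi(\g)+k(\g)\eta .
\]
By \eqref{est:q}, $|(N\p_\xi)^j\varrho|\les N\eta^2\min(\beta,N^{1/2})$. Also $\check\omega_1$ is a Schwartz function and $r\ge1/N$. So replacing $e^{i\varrho}$ by $1$ costs $O(\beta)$, and replacing $b(\g-\eta)$ by its Taylor polynomial of degree two costs $O(N(Nr)^{-3})$. Note that $N(Nr)^{-3}=\tau^{-1}(N\tau)^{-1/2}$. As $\omega'(k)=q$ and $\omega''(k)=2/k$, up to these errors and the term $\frac12\p V\,b=O(\beta)$ we obtain
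\begin{equation}\label{WKB}
e^{-i\phi}(\p_t-\cH)(e^{i\phi}b)=iHb+\Big(\p_tb-(q+V)\p b+\frac ik\p^2b\Big),\qquad H=\p_t\phi-\omega(k)-Vk .
\end{equation}

Since $\dot\xi=\xi\,\p V(y)$, we have
\[
\p_tb=(c+V(y))\p b-\frac a{\xi r^2}\p_\sigma\chi+O(\beta).
\]
By \eqref{est:q}, $(q+V-c-V(y))\p b=O(\beta)$ and $(k^{-1}-\xi^{-1})\p^2b=O(\beta)$. The bracket in \eqref{WKB} is therefore
\[
-\frac a{\xi r^2}(\p_\sigma-i\p_z^2)\chi+O(\beta)=O(1+\beta).
\]

It remains to compute $H$ for $|\g-y|\le\delta N^{-1/2}$. At $\g=y$ it equals $-\xi\dot y-\omega(\xi)-V\xi=2\xi$. Moreover
\[
\p H=\tfrac12kZ,\qquad Z=\p_tq-(q+V)\p q-2\p V .
\]
Differentiating $q(t,y(t))=c(t)$ shows that $Z=0$ at $\g=y$. Differentiating $Z$ in $\g$ and using $\p q=G$ gives
\[
\p Z=\p_cG(t,\g,q)\,Z+\cE(t,\g,q).
\]
Hence $|\p_c^jZ|\les\beta^2|\g-y|$ for $j\le2$, and $(H-2\xi)b=O(Nr^2\beta^2)=O(\tau\beta^2)$.
\end{proof}

Since $\cH$ is skew-adjoint, Lemma \ref{lemm:packet} says that along rays
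\begin{equation}\label{transport}
\Big(\frac d{dt}+2i\xi\Big)\cT_tw=\cT_t(\p_t-\cH)w+\cT[e]w .
\end{equation}
Let $U(t,t')$ be the propagator of $\frac d{dt}+2i\xi$ on $L^2(dy\,d\xi)$. It is composition with the flow followed by multiplication by a function of modulus one, so it is unitary.

\subsection{Proof of Proposition \ref{prop:Str}}
Let $P$ be a smooth real Fourier cutoff, equal to $1$ on $[N/3,3N]$ and supported in $[N/4,4N]$. Let $\cA$ be the norm of
\[
L^{4/3}([0,T];L^1)\ni f\longmapsto\int_0^TS(0,t)Pf(t)\,dt\in L^2 .
\]
It is finite by Bernstein's inequality. By duality and Duhamel's formula it suffices to prove that $\cA\les N^{1/4}$. Let $f$ have norm one, and write $|f|_I=\|f\|_{L^{4/3}(I;L^1)}$. We must estimate
\begin{equation}\label{square}
\iint\big\langle S(0,t)Pf(t),S(0,t')Pf(t')\big\rangle\,dt\,dt' .
\end{equation}

Let $K$ be a large constant. We use a Whitney decomposition of $[0,T]^2$ into squares $I\times I'$, where $I$ and $I'$ are nonadjacent dyadic subintervals with adjacent parents and length $\tau=2^{-j}T\ge K/N$. What is left lies in $\{|t-t'|\les K/N\}$. There, Bernstein's inequality bounds the integrand by
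\begin{equation}\label{disp}
C_KN^{\frac12}|t-t'|^{-\frac12}\|f(t)\|_1\|f(t')\|_1 .
\end{equation}

Fix a square $I\times I'$ and a time $t_0$ between the two intervals. Its contribution to \eqref{square} is $\langle w_I(t_0),w_{I'}(t_0)\rangle$, where $w_I(t_0)=\int_IS(t_0,t)Pf(t)dt$. This is the value at $t_0$ of the solution $w_I$ of $(\p_t-\cH)w_I=\pm\mathbf 1_IPf$ that vanishes on the side of $I$ away from $t_0$. By the definition of $\cA$, $\sup_t\|w_I\|_2\le\cA|f|_I$. We have $a^2(D/N)P=P$, and $[a^2(D/N),\cH]$ has norm $O(\beta)$ by \eqref{cmt}. So \eqref{beta} gives
\[
\|(1-a^2(D/N))w_I(t_0)\|_2\les\eps_\tau\cA|f|_I .
\]
Similarly, \eqref{transport}, \eqref{Bessel} and \eqref{beta} give
\[
\Big\|\cT_{t_0}w_I(t_0)-\int_IU(t_0,t)\cT_tPf(t)\,dt\Big\|_2\les\eps_\tau\cA|f|_I .
\]
The same bounds hold for $I'$. With Lemma \ref{lemm:iso} we conclude that
\[
|\langle w_I(t_0),w_{I'}(t_0)\rangle|\le\int_I\int_{I'}\big|\langle\cT_tPf(t),U(t,t')\cT_{t'}Pf(t')\rangle\big|\,dt'dt+C\eps_\tau\cA^2|f|_I|f|_{I'} .
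\]
Take absolute values inside the integrals defining $\cT_t$ and $\cT_{t'}$. The last integrand is then at most $C\|f(t)\|_1\|f(t')\|_1$ times
\[
\sup_{\g,\g'}\frac1r\int_\R\int_{N/5}^{5N}\Big\langle\frac{\g'-y}r\Big\rangle^{-2}\Big\langle\frac{\g-y(t)}r\Big\rangle^{-2}d\xi\,dy,
\]
where $y(t)$ is the position at time $t$ of the ray through $(y,\xi)$ at time $t'$. By Lemma \ref{lemm:ray}, the $\xi$ integral of the second factor is $O(rN/\tau)$. So the supremum is $O(rN/\tau)=O((N/\tau)^{1/2})$, and this integrand also obeys \eqref{disp}.

For fixed $\tau$, each $I$ belongs to at most three pairs, so $\sum|f|_I|f|_{I'}\les\sum|f|_I^2\le1$. Also $\sum_\tau\eps_\tau\les T^{1/4}+K^{-1/2}$. Applying the Hardy--Littlewood--Sobolev inequality to \eqref{disp}, we arrive at
\[
\cA^2\le C_KN^{\frac12}+C\big(T^{\frac14}+K^{-\frac12}\big)\cA^2 .
\]
We take $K$ large and $T_0$ small, and absorb the last term. \qed

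\section{Propagation of the norm and of the arc chord condition}\label{sec:prop}

\begin{lemm}\label{lemm:B}
There are $T_1$ and $C_1$, depending only on $M_1$, with the following property. If \eqref{hyp1} and \eqref{hyp2} hold on $[0,T]$, $T\le T_1$ and $C_1T^{1/4}\|B\|_{L^4(0,T)}^2\le1$, then $\|B\|_{L^4(0,T)}\le C_1$.
\end{lemm}

\begin{proof}
Fix $N\ge N_0$ and use the frame of Section \ref{sec:V}. By Proposition \ref{prop:G}, the pair $(V^\flat,G)$ satisfies the hypotheses of Proposition \ref{prop:Str} with $\beta=CB^2$. Let $\chi$ be a Schwartz function with $|\chi|\ge1$ on $[-\pi,\pi]$ and spectrum in $[-1,1]$. Let $v_N^+=m(D/N)v_N$ be the positive frequency part of $v_N$, where $m\in C_c^\infty(0,\infty)$. Then $w=\chi v_N^+$ has spectrum in $[N/3,3N]$ and
\begin{align*}
(\p_t-\cH)w={}&\chi\big(m(D/N)e_N+[m(D/N),V\p]v_N+(V-V^\flat)\p v_N^+\big)\\
&-[i\omega(D),\chi]v_N^+-V^\flat\chi'v_N^+-\tfrac12\p V^\flat w .
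\end{align*}
The norm of the right side in $L^2(\R)$ is $O(\|e_N\|_2+B^2\|v_N\|_2)$. Since $v$ is real, it follows that
\[
\|v_N\|_{L^4L^\infty}\les N^{\frac14}\Big(\|v_N(0)\|_2+\int_0^T\big(\|e_N\|_2+B^2\|v_N\|_2\big)dt\Big).
\]
For $N<N_0$ this follows from Bernstein's inequality and the $L^2$ estimate for $v_N$. By Minkowski's inequality and Proposition \ref{prop:energy} with $\rho_\mu=\mu^{3/4}$,
\[
\|B\|_{L^4}^2\les1+\sum_NN\|v_N\|_{L^4L^\infty}^2\les\Big(1+\int_0^TB^2\Big)^2 .
\]
Finally, $\int_0^TB^2\le T^{1/2}\|B\|_{L^4}^2\le1$.
\end{proof}

\begin{prop}\label{prop:apriori}
For every $M$ there are $T$ and $M'$ such that the solution with any smooth datum $x^o\in\cX_M$ exists and is smooth on $[0,T]$, with
\begin{equation}\label{apriori}
x(t)\in\cX_{M'},\qquad\|B\|_{L^4(0,T)}+\|\p_tx\|_{L^\infty L^\infty}\le M',\qquad\|x(t)-x(t')\|_{C^1}\le M'|t-t'|^{\frac15}.
\end{equation}
\end{prop}

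\begin{proof}
Let $\rho_\mu=\mu^{3/4}$. Consider an $H^k$ solution, $k\ge12$, on an interval $[0,T]$ where
\begin{equation}\label{boot}
\ell\le2\ell(0),\qquad\|F(x)\|_\infty\le2M,\qquad\|v\|_\rho\le2\|v(0)\|_\rho+1 .
\end{equation}
These bounds imply \eqref{hyp1} and \eqref{hyp2} with some $M_1=M_1(M)$. Assume also that $\|B\|_{L^4}\le2C_1$. If $T$ is small in terms of $M$, Lemma \ref{lemm:B} improves this to $\|B\|_{L^4}\le C_1$, and Proposition \ref{prop:energy} improves the third bound in \eqref{boot}.

By \eqref{CDE} and \eqref{ld}, $\|\p_tx\|_\infty\les\|\p x\|_{C^{1/4}}+\|\p x\|_{H^{1/2}}^2\les1$. Interpolation with the $C^{5/4}$ bound gives the last estimate in \eqref{apriori}. In particular
\[
\frac{|x_-(t)|}{|\eta|}\ge\frac1M-CT^{\frac15},\qquad|\ell(t)-\ell(0)|\le CT^{\frac15}.
\]
This improves the first two bounds in \eqref{boot}. By continuity, all the bounds hold on an interval depending only on $M$, as long as the solution exists. On that interval Proposition \ref{prop:energy} bounds the $H^k$ norm, so Theorem \ref{theo:classical} continues the solution to the whole interval. This holds for every $k$, and the solutions agree by uniqueness.
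\end{proof}

\section{Stability}\label{sec:stab}
A \emph{chart} is a smooth embedding $X:\T\times[-1,1]\to\R^2$ with $\p_hX\wedge\p_\alpha X>0$ such that the curves $X(\cdot,h)$ run counterclockwise. For a graph $y(\alpha)=X(\alpha,f(\alpha))$, equation \eqref{normal} becomes
\begin{equation}\label{chart}
\p_tf=\cN(f):=\frac1{(\p_hX\wedge\p_\alpha X)(\alpha,f)}\int_\T\frac{\p_\alpha y(\alpha)\wedge\p_\alpha y(\alpha-\eta)}{|y_-|}\,d\eta .
\end{equation}
On sets of graphs with $|f|\le\frac12$ that are bounded in $C^1$, we have $d(D,\wt D)\simeq\|f-\wt f\|_2$. The map $\cN$ is continuous from $C^{9/8}$ to $C^0$. It is $C^2$ from $H^3$ to $L^2$, with derivatives bounded on bounded sets.

\begin{lemm}\label{lemm:stab}
Let $f,\wt f$ be smooth solutions of \eqref{chart} on $[t_0,t_1]\subset[0,1]$, bounded by $\frac12$ in $L^\infty$, by $M_1$ in $C^1$ and by $K$ in $H^{12}$. Suppose that the front $f$ satisfies \eqref{hyp1}, and let $B$ be its control parameter. There is $C$, depending only on $M_1$ and the chart, and $\delta_0>0$, depending also on $K$, such that $\|(\wt f-f)(t_0)\|_2\le\delta_0$ implies
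\[
\|(\wt f-f)(t)\|_2\le C\exp\Big(C\int_{t_0}^tB^2\Big)\|(\wt f-f)(t_0)\|_2,\qquad t\in[t_0,t_1].
\]
\end{lemm}

\begin{proof}
We first linearize \eqref{normal} at a solution of \eqref{CDE}. Let $\dot x$ be a variation of $x$ and $w=\dot x\wedge\p x$. A prime denotes evaluation at $\g'=\g-\eta$. The variation of $\p_tx\wedge\p x$ is $\p_tw-\p(\dot x\wedge\p_tx)$, where
\[
\dot x\wedge\p_tx=\int_\T\frac{w-\dot x\wedge\p x'}{|x_-|}\,d\eta+\lambda w .
\]
The variation of $\Psi(x)$ is $\int_\T(w'-\dot x\wedge\p x')|x_-|^{-1}d\eta$. This follows from Green's formula for the kernel $(\eps^2+|z|^2)^{-1/2}$, on letting $\eps\to0$. So the linearized equation is
\begin{equation}\label{lin}
\p_tw=\p\Big(\int_\T\frac{w-w'}{|x_-|}\,d\eta+\lambda w\Big).
\end{equation}
For graphs over the line, compare \cite{AA1}. Symmetrizing and integrating by parts, we find
\[
\frac12\frac d{dt}\|w\|_2^2=-\frac14\iint\frac{x_-\cdot\p x_-}{|x_-|^3}|w-w'|^2\,d\eta\,d\g+\frac12\int\p\lambda\,w^2 .
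\]
Since the speed is constant,
\[
2x_-\cdot\p x_-=\int_{\g'}^\g\big(|\p x(\g'')-\p x'|^2-|\p x(\g'')-\p x|^2\big)d\g''=O(|\eta|\varpi^2).
\]
By \eqref{sum} and Lemma \ref{lemm:e}, $\frac d{dt}\|w\|_2\les B^2\|w\|_2$.

Now $\dot f=\wt f-f$ solves $\p_t\dot f=d\cN(f)\dot f+O_{L^2}(\|\dot f\|_{H^3}^2)$, and $\|\dot f\|_{H^3}^2\les_K\|\dot f\|_2^{3/2}$ by interpolation. Let $x$ be the constant speed parametrization of the front $f$, and let $\dot x=\dot f\,\p_hX$. Then $\|w\|_2\simeq\|\dot f\|_2$, and $w$ solves \eqref{lin} up to an error $O_K(\|w\|_2^{3/2})$ in $L^2$. Thus
\[
\frac d{dt}\|w\|_2\le CB^2\|w\|_2+C_K\|w\|_2^{\frac32}.
\]
Since $B\les_K1$, the lemma follows from a continuity argument.
\end{proof}

\begin{prop}\label{prop:stab}
For every $M$ there are $T$ and $C$ such that \eqref{Lip} holds for all smooth data in $\cX_M$.
\end{prop}

\begin{proof}
The set $\cX_M$ is compact in $C^1$, and all curves close in $C^1$ to a given one are graphs in a common chart. So there are finitely many charts and $d_0>0$ with the following property. Any two curves of $\cX_M$ at distance at most $d_0$ are graphs $f^0,f^1$ in one of these charts, with $|f^j|\le\frac14$ and $\|f^j\|_{H^{7/4}}\les_M1$. If the initial distance exceeds $d_0$, then \eqref{Lip} follows from \eqref{apriori}.

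Otherwise consider the data $f^\vs=(1-\vs)f^0+\vs f^1$, $\vs\in[0,1]$. After reparametrization they lie in some $\cX_{M''}$ with $M''=M''(M)$. By Proposition \ref{prop:apriori}, on an interval depending only on $M$ the corresponding solutions remain graphs in the chart and satisfy the hypotheses of Lemma \ref{lemm:stab}. Here $M_1$ and $\int B^2$ are bounded in terms of $M$, and $K$ is independent of $\vs$ by Proposition \ref{prop:energy}. We apply Lemma \ref{lemm:stab} to consecutive points of a fine partition of $[0,1]$ and add the results. This gives $\|(f^1-f^0)(t)\|_2\le C\|(f^1-f^0)(0)\|_2$.
\end{proof}

\section{Proof of the main results: Theorems \ref{theo:front} and \ref{theo:main}}\label{sec:proof}

\subsection{Existence}
Let $x^o\in H^s\cap\cX_M$. By mollifying and reparametrizing we obtain smooth $x_n^o\in\cX_{2M}$ converging to $x^o$ in $H^s$. Proposition \ref{prop:apriori} gives solutions $x_n$ on a common interval $[0,T]$. The initial angles converge in $\dot H^{s-1}$. So there is a weight $\rho$ with $\rho_\mu/\mu^{s-1}\to\infty$ and $\sup_n\|v_n(0)\|_\rho<\infty$. By Proposition \ref{prop:energy}, $\|v_n(t)\|_\rho$ is bounded uniformly in $n$ and $t$. Hence the $x_n(t)$ lie in a compact subset of $H^s$.

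By \eqref{apriori} and the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];H^s)$. The limit $x$ solves \eqref{CDE}--\eqref{ld}, by the continuity of $Q$ and $\lambda$. It satisfies \eqref{apriori} by Fatou's lemma, so $\p\lambda\in L^2_tL^\infty$. Regularizing the kernel as above shows that, for any curve in $\cX_M$,
\begin{equation}\label{flux}
\int_Du\cdot\nabla\varphi=-\int_\T\varphi(x)\,\p_\g[\Psi(x)]\,d\g .
\end{equation}
So \eqref{normal} implies \eqref{weak}.

By Proposition \ref{prop:stab}, the limiting domain $\Phi_tD(0)$ does not depend on the approximating sequence, and the maps $\Phi_t$ satisfy \eqref{Lip}. Using $x_n(t')$ as approximations of $x(t')$, we also see that $\Phi_{t+t'}=\Phi_t\Phi_{t'}$ for small $t,t'\ge0$.

\subsection{Uniqueness}
Let $D(t)$ be any $H^{7/4}$ sharp front. By \eqref{weak}, $\mathbf 1_{D(t)}$ is weakly continuous in time. By the compactness of $\cX_M$, the boundary is then continuous in $C^1$, up to a shift of the parameter. It therefore suffices to show that $D(t)=\Phi_tD(0)$ for small $t$.

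For small $t$, all the domains $\Phi_{t'}D(\tau)$ with $0\le\tau,t'\le t$ are bounded by graphs in one chart, and we identify them with their graph functions. Let $f(\tau)$ be the graph of $\p D(\tau)$. In \eqref{weak} and \eqref{flux} take test functions that depend only on $\alpha$ near these graphs. We obtain
\[
\p_t\int_0^f(\p_hX\wedge\p_\alpha X)\,dh=-\p_\alpha[\Psi(y)]
\]
in integrated form. Since $f$ is continuous in time with values in $C^{9/8}$, the right side is continuous, and $f$ solves \eqref{chart} classically.

Both $\delta\mapsto f(\tau+\delta)$ and $\delta\mapsto\Phi_\delta f(\tau)$ solve \eqref{chart} and start from $f(\tau)$. They are Lipschitz in $L^\infty$ and bounded in $C^{5/4}$, uniformly in $\tau$. Since $\cN$ is uniformly continuous on compact subsets of $C^{9/8}$, both equal $f(\tau)+\delta\cN(f(\tau))+o(\delta)$ in $L^\infty$, uniformly in $\tau$. By \eqref{Lip} for $\Phi$,
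\[
\|\Phi_{t-\tau-\delta}f(\tau+\delta)-\Phi_{t-\tau}f(\tau)\|_2\le C\|f(\tau+\delta)-\Phi_\delta f(\tau)\|_2=o(\delta).
\]
Hence $\tau\mapsto\Phi_{t-\tau}f(\tau)$ is constant, and $f(t)=\Phi_tf(0)$. This proves Theorem \ref{theo:front}.

Let now $\wt x$ be another solution as in Theorem \ref{theo:main}, with the same datum as $x$. The two fronts coincide, so $\wt x(\g,t)=x(\g+a(t),t)$ with $a\in C^1$ and $a(0)=0$. Comparing the equations gives $\wt\lambda(\g)=\lambda(\g+a)+\dot a$. Both $\lambda$ and $\wt\lambda$ vanish at $-\pi$, so $|\dot a|\le\|\p\lambda\|_\infty|a|$. Since $\p\lambda\in L^2_tL^\infty$, we get $a=0$.

\subsection{Continuous dependence}
Let $x_n^o\to x^o$ in $H^s\cap\cX_M$. Choose smooth $x^o_{n,j}\in\cX_{2M}$ within $1/(n+j)$ of $x_n^o$ in $H^s$. These data form a relatively compact set, so a single weight $\rho$ works for all of them. As in the existence proof, the solutions $x_n$ form a relatively compact subset of $C([0,T];H^s)$. Every limit point solves \eqref{CDE}--\eqref{ld} with datum $x^o$, and so equals $x$. \qed

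\section{Sharpness: proof of Theorem \ref{theo:sharp}}\label{sec:sharp}
We use the chart $X=e^{h+i\alpha}$, and in this section $\p=\p_\alpha$. Write $f'=f(\alpha-\eta)$ and $f_-=f-f'$. Equation \eqref{chart} holds with
\begin{equation}\label{polar}
\cN(f)=e^{-f}\int_\T e^{-f_-/2}\,\frac{\p f_-\cos\eta-(1+\p f\,\p f')\sin\eta}{2\big(\sinh^2(f_-/2)+\sin^2(\eta/2)\big)^{1/2}}\,d\eta .
\end{equation}
Its linearization at $f=0$ is $i\omega_0(D)$, where for $k\ne0$
\begin{align*}
\omega_0(k)&=\int_\T\frac{k(1-\cos k\eta)\cos\eta+\frac12\sin k\eta\sin\eta}{2|\sin(\eta/2)|}\,d\eta=4k\sum_{j=2}^{|k|}\frac1{2j-1}\\
&=\Omega_*(k)+O(|k|^{-1}).
\end{align*}
Here $\Omega_*(\xi)=\Omega(\xi)+c_*\xi$ for a constant $c_*$.

Fix $a\in(0,\frac12)$ with $s<\frac32+\frac a2$, and fix $K\ge\pi$. Unless stated otherwise, constants may depend on $a$ and $K$ but not on the large integer $N$. Put
\[
\eps=N^{-a},\qquad r=\frac1{N\eps},\qquad t_*=\frac1{N\eps^2},\qquad L=\frac{\eps r^{1/2}}N=N^{-\frac32}\eps^{\frac12}.
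\]
Then $N^{-1}\le\eps^2$, and both $t_*$ and $N^sL$ tend to $0$.

\subsection{The approximate solution}
Suppose that
\begin{equation}\label{size}
\|\p^jf\|_2\les N^jL,\qquad\|\p^jf\|_\infty\les N^{j-1}\eps\qquad\text{for all }j\ge0 .
\end{equation}
We claim that
\begin{equation}\label{expand}
\cN(f)=i\omega_0(D)f+\cC(f)+O_{L^2}(\eps^3NL\log N),\qquad\cC(f)=-\frac12\int_\R\frac{f_-^2\,\p f_-}{|\eta|^3}\,d\eta .
\end{equation}
Indeed, $\p^jf_-$ obeys \eqref{size} with an extra factor $\min(1,N|\eta|)$. With $\mathsf S=|\sin(\eta/2)|$, the reciprocal of the denominator in \eqref{polar} is
\[
\frac1{2\mathsf S}\Big(1-\frac{f_-^2}{8\mathsf S^2}+O\Big(\frac{f_-^4}{\mathsf S^4}\Big)\Big).
\]
We go through the three terms of the numerator, measuring errors in $L^2$.
\begin{itemize}
\item In the term $\p f_-\cos\eta$, dropping the exponentials costs $O(\eps L\log N)$. The quartic remainder costs $O(\eps^4NL)$. Replacing the cubic term by $\cC(f)$ costs $O(\eps^2N^{-1}L\log N)$.
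\item In the term $-\sin\eta$, the constant part integrates to zero and the linear part is included in $\omega_0$. The rest is $O(\eps L)$, because $\|\int f_-^2\eta^{-2}d\eta\|_2\les\eps L$.
\item The leading part of the last term is $-\p f\int\p f'\sgn(\eta)\cos(\eta/2)\,d\eta$. This is $O(\eps L)$ after an integration by parts in $\eta$. The corrections are $O(\eps^2L)$.
\end{itemize}
Since $\eps L\le\eps^3NL$, this proves \eqref{expand}.

Let $k_1=\int_\R(1-\cos\eta)^2|\eta|^{-3}d\eta>0$. For $b\in[1,2]$, the soliton
\[
\varphi_b(y,\sigma)=(2/k_1)^{\frac12}\,b\sech(by)\,e^{-ib^2\sigma}
\]
solves $i\p_\sigma\varphi=\p_y^2\varphi+k_1|\varphi|^2\varphi$. Put
\[
\Theta=N\alpha+\Omega_*(N)t,\qquad E=\frac\eps N\sum_{n\in\mathbb Z}\varphi_b\Big(\frac{\alpha+\Omega_*'(N)t+2\pi n}r,\frac t{t_*}\Big).
\]
Up to an error $O(N^{-\infty})$,
\begin{equation}\label{NLS}
\p_tE=\Omega_*'(N)\p E-\frac iN\p^2E-ik_1N^3|E|^2E .
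\end{equation}

Let $f_1=2\re(Ee^{i\Theta})$. In $\cC(f_1)$ replace $(Ee^{i\Theta})_-$ by $Ee^{i\Theta}(1-e^{-iN\eta})$, and replace its derivative by $iN$ times this. The changes in $(f_1)_-$ and $N^{-1}\p(f_1)_-$ are $O_{L^2}(\eps N|\eta|L)$, so the total error is $O_{L^2}(\eps^3NL)$. Computing the resulting integrals, we get
\begin{equation}\label{cubic}
\cC(f_1)=2\re\big(-ik_1N^3|E|^2Ee^{i\Theta}+ik_3N^3E^3e^{3i\Theta}\big)+O_{L^2}(\eps^3NL)
\end{equation}
for a real constant $k_3$. Since $3\Omega_*(N)-\Omega_*(3N)=-6N\log3$, we define
\[
f^{\app}=f_1+f_3,\qquad f_3=-\frac{k_3}{6\log3}\,2\re\big(N^2E^3e^{3i\Theta}\big).
\]
Both $f_1$ and $\eps^{-2}f_3$ satisfy \eqref{size}, so $\cC(f^{\app})-\cC(f_1)=O_{L^2}(\eps^4NL)$.

The Fourier coefficients of $E$ and $E^3$ decay rapidly beyond frequency $1/r=\eps N$. We may therefore replace $\omega_0$ by $\Omega_*$ and expand it to second order at $N$ and to first order at $3N$, with errors $O_{L^2}(\eps^3NL)$. By \eqref{NLS}, $(\p_t-i\omega_0(D))f_1$ then equals the first harmonic in \eqref{cubic}. Likewise $(\p_t-i\omega_0(D))f_3$ equals the third harmonic, up to $O_{L^2}(\eps^2L/r)=O_{L^2}(\eps^3NL)$. Hence
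\begin{equation}\label{residual}
\|\p_tf^{\app}-\cN(f^{\app})\|_2\les\eps^3NL\log N=\frac{\eps L\log N}{t_*}.
\end{equation}

\subsection{Control of the error}
For $\tau\in[0,Kt_*]$ let $f^\tau$ be the exact solution with $f^\tau(\tau)=f^{\app}(\tau)$. Let $t_1\le Kt_*$ be such that, for all $0\le\tau\le t\le t_1$, the solution $f^\tau(t)$ exists and
\begin{equation}\label{boot2}
\|\p^j(f^\tau-f^{\app})(t)\|_\infty\le N^{j-1}\eps,\qquad j=0,1,2 .
\end{equation}
The angle $v$ of $f^\tau$ then satisfies $\|v-\langle v\rangle\|_\infty\les\eps$ and $\|\p_\g v\|_\infty\les N\eps$. Thus $\|v_\mu\|_\infty\les\eps\min(1,N/\mu)$. For large $N$, \eqref{hyp1} holds with an absolute $M_1$, and $B^2\les N\eps^2$. In particular $\int_\tau^{t_1}B^2\les1$.

By \eqref{size}, $\|v(\tau)\|_{\dot H^k}\les_kN^k$. Proposition \ref{prop:energy}, which does not use \eqref{hyp2}, and the tame estimates give
\begin{equation}\label{high}
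\|f^\tau(t)\|_{H^k}\les_kN^k\qquad\text{for all }k .
\end{equation}
For fixed $N$ and $\delta\to0$, uniformly in $\tau$,
\[
\|f^\tau(\tau+\delta)-f^{\tau+\delta}(\tau+\delta)\|_2=\delta\,\|(\p_tf^{\app}-\cN(f^{\app}))(\tau)\|_2+O(\delta^2).
\]
We apply Lemma \ref{lemm:stab} to $f^\tau$ and $f^{\tau+\delta}$, sum over a partition, and let its mesh tend to $0$. Since $f^t(t)=f^{\app}(t)$, \eqref{residual} gives
\begin{equation}\label{error}
\|(f^\tau-f^{\app})(t)\|_2\les\eps L\log N .
\end{equation}
Now interpolate \eqref{error} with \eqref{high} for a large $k$. For every $\delta>0$ and $j\le2$,
\[
\|\p^j(f^\tau-f^{\app})\|_\infty\les_\delta N^{j+\frac12+\delta}\eps L=N^{j-1+\delta}\eps^{\frac32},\qquad\|f^\tau-f^{\app}\|_{H^s}\les_\delta N^{s+\delta}\eps L,
\]
where we have assumed, as we may, that $s\ge0$. With $\delta<a/2$ and $N$ large, this improves \eqref{boot2}. By \eqref{high} and Theorem \ref{theo:classical}, the solutions $f^\tau$ extend by a time independent of $\tau$. A continuity argument therefore allows us to take $t_1=Kt_*$. In particular, $f^0$ exists on $[0,Kt_*]$, satisfies \eqref{error}, and tends to $0$ in $H^s\cap C^1$ uniformly on this interval as $N\to\infty$.

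\subsection{Conclusion}
Let $f$ and $\wt f$ be the solutions $f^0$ obtained from $b=1$ and $b=(1+\pi/K)^{1/2}$. At $\sigma=0$ the two solitons differ by $O(1/K)$ in $L^2$, and at $\sigma=K$ they have opposite phases. By \eqref{error}, for $N$ large in terms of $K$ and with absolute constants $c$ and $C$,
\[
0<\|(f-\wt f)(0)\|_2\le\frac{CL}K,\qquad\|(f-\wt f)(Kt_*)\|_2\ge cL .
\]
We take $K=n$ and choose $N=N(n)$ so large that $t_n=Kt_*$ and the $H^s\cap C^1$ norms of $f$ and $\wt f$ are at most $1/n$. Since $d\simeq\|f-\wt f\|_2$, Theorem \ref{theo:sharp} follows. \qed

\end{document}
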